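# Sharp embedding and sketching bounds for the earth mover's distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gartland and Ostrovskii proved that the earth mover's distance over the $m\times m$ grid has $L_1$-distortion $\Theta(\log m)$. With Rabani and Young they obtained $\Theta(d\log m)$ in dimension $d$. We strengthen these theorems in two ways. First, the same lower bound holds for embeddings into squared Hilbert space, and even for communication protocols of constant length. Second, we determine the distortion for $s$-point multisets: it is $\Theta(\min\{\log s,d\log m\})$, uniformly in all three parameters. The upper bound comes from a new nonlinear embedding of the $s$-point multisets of $L_1$ into $L_1$, with distortion $O(\log s)$. It settles Indyk's problem on $s$-point subsets of the plane, with the same answer $\Theta(\log s)$ in every higher dimension.

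## 1. Introduction

For a metric space $(X,\rho)$, let $\mathcal P_\infty(X)$ be the set of finitely supported probability measures on $X$, with the earth mover's distance
$$W(\mu,\nu)=\min_\pi\sum_{x,y}\pi(x,y)\rho(x,y)=\max\{\mu(g)-\nu(g): g\text{ is 1-Lipschitz}\}.$$
Here $\pi$ ranges over couplings, and $\mu(g)=\int g\,d\mu$. The second formula defines the norm of the transportation cost space $\mathrm{TC}(X)$ of signed measures of total mass zero.

Let $\mathcal P_s(X)$ consist of the measures whose masses are multiples of $1/s$, that is, the $s$-point multisets. Put $[m]=\{0,\dots,m-1\}$ and give $[m]^d$ the $\ell_1$ metric. Logarithms are natural. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, are universal.

For a metric space $(\mathcal M,\rho)$ we use three notions.

- $c_1(\mathcal M)$ is the least distortion of an embedding into an $L_1$-space.
- $c_{\rm neg}(\mathcal M)$ is the least $D$ for which some Hilbert-space-valued map $F$ satisfies $\rho(x,y)\le\|Fx-Fy\|^2\le D\rho(x,y)$.
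- For $b,D\ge1$, the space $\mathcal M$ is *$(b,D)$-estimable* if the following holds for every $r>0$. Two players holding $x,y\in\mathcal M$ can distinguish $\rho(x,y)\le r$ from $\rho(x,y)>Dr$ with probability at least $2/3$, by exchanging at most $b$ bits. They may use public coins and any number of rounds. The output is determined by the transcript and the coins. Sketches are a special case.

Since $\|x-y\|_1^{1/2}$ is a Hilbertian metric, $c_{\rm neg}\le c_1$. The ratio can be unbounded [KV].

### Previous results

**$L_1$ lower bounds.** After work of Khot and Naor [KN] and Naor and Schechtman [NS], the best result is
$$c_1(\mathrm{TC}([m]^d))=c_1(\mathcal P_\infty([m]^d))\asymp d\log m\qquad(m,d\ge2).\tag{1}$$
The lower bound is due to Gartland and Ostrovskii [GO, Theorem 1.1] for $d=2$, and to Gartland, Ostrovskii, Rabani and Young [GORY, Theorem 1.1] in general. The upper bound comes from [Ch, IT, FRT].

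**Other targets.** For the Hamming cube, Andoni, Indyk and Krauthgamer [AIK] proved $bD\gtrsim d$. For planar grids the known results are qualitative. Naor and Schechtman excluded uniform embeddings into Hilbert space. Andoni, Krauthgamer and Razenshteyn [AKR] showed that $b$ and $D$ cannot both stay bounded. Their quantitative bound for norms, $c_1\lesssim bD\log(\dim)$, gives nothing here, even when combined with (1).

**Sets of $s$ points.** Indyk [MN, Problem 2.17] asked for the $L_1$-distortion of the space of uniform measures on $s$-point subsets of $\mathbb R^2$. The lower bound $\Omega(\log s)$ is in [GO]. The relevant upper bounds are:

- $c_1(\mathcal P_s([m]^d))\lesssim\log s\,\log(dm)$ [AIK];
- distortion $O(\log s)$ in the plane, but into $\ell_{1-\varepsilon}$ rather than $\ell_1$ [BI];
- approximation $\tilde O(\log s)$ by trees and hash families that depend on the data set [CJLW, JWZ]. These do not embed the whole space.

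### New results

**Theorem 1.** *Let $m,d\ge2$ and $2\le s\le\infty$. Put $\mathcal M=\mathcal P_s([m]^d)$ and $\Lambda=\min\{\log s,\ d\log m\}$.*

*(a) If $\mathcal M$ is $(b,D)$-estimable, then $bD\ge c\Lambda$. Conversely, $\mathcal M$ is $(4,C\Lambda)$-estimable.*

*(b) We have $c\Lambda\le c_{\rm neg}(\mathcal M)\le c_1(\mathcal M)\le C\Lambda$.*

Already the case $d=2$, $s=\infty$ strengthens the main theorem of [GO]. It shows that $\Theta(\log m)$ is the optimal approximation for constant-size sketches of planar earth mover's distance.

Theorem 1 follows from (1) and the next two theorems, which are proved from scratch.

**Theorem 2.** *For every $X\subseteq L_1$ there is a map $\Phi$ from $\mathcal P_\infty(X)$ into an $L_1$-space such that, for all $\mu,\nu$ and every coupling $\pi$ of them,*
$$W(\mu,\nu)\le\|\Phi\mu-\Phi\nu\|_1\le2100\sum_{\pi(x,y)>0}\pi(x,y)\,\rho(x,y)\log\frac{e}{\mu(x)\nu(y)}.$$
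*Consequently, $c_1(\mathcal P_s(X))\lesssim c_1(X)\log s$ for every metric space $X$ and every $s\ge2$.*

**Theorem 3.** *Let $Y$ be an $n$-point metric space whose nonzero distances lie in $[1,n]$. Suppose that $X$ contains $n$ isometric copies of $Y$ at mutual distances at least $\operatorname{diam}Y$. If $s\ge n^{10}$ and $\mathcal P_s(X)$ is $(b,D)$-estimable, then $bD\gtrsim c_1(\mathrm{TC}(Y))$.*

**Corollary 4.**

1. *(Indyk's problem.) Let $s\ge2$, $1\le p\le2$ and $2\le d\le\infty$. The uniform measures on $s$-point subsets of $\ell_p^d$ have $c_1\asymp c_{\rm neg}\asymp\log s$.*
2. *For $0<\alpha\le1/2$, the Hilbert distortion of $(\mathcal P_s([m]^d),W^\alpha)$ is $\asymp\Lambda^\alpha$.*
3. *Theorem 1 also holds over the $k$-th diamond graph and the $k$-th Laakso graph, $k\ge1$, with $\Lambda=\min\{\log s,k\}$.*

We do not claim that $bD\gtrsim\Lambda$ is sharp when $b$ is unbounded.

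**Ideas taken from earlier work.** Section 2 uses random-cut hierarchies as in [AIK]. It weights cells by distances between random representatives, an idea of [CJLW], and telescopes logarithms of masses as in [FRT]. The new step is to compute the weights from the single measure being embedded, and to show that this still separates it from every other measure.

Theorem 3 is a quantitative form of the $\ell_1$-sum principle of Kalton [Ka], used in [NS, AKR]. Its information-theoretic step follows [BJKS, AJP, AKR]. The new step is a comparison of Cauchy random vectors, which needs only $n$ summands and loses only a constant factor.

## 2. Proof of Theorem 2

It suffices to treat finite $X$, because an ultraproduct of $L_1$-spaces is an $L_1$-space. Write the metric as a sum of cuts:
$$\rho=\sum_H\sigma_H\rho_H,\qquad \rho_H(x,y)=|\mathbf 1_H(x)-\mathbf 1_H(y)|,\qquad\sigma_H>0.$$
Here $H$ ranges over a family of subsets of $X$. Put $\chi_H=2\cdot\mathbf 1_H-1$.

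### 2.1. The map attached to a hierarchy

A *hierarchy* $T$ is a rooted tree of nonempty subsets of $X$, called cells. Its root is $X$, its leaves are the singletons, and each other cell is partitioned by its two or more children. Whenever $Q$ is a non-root cell, $P$ denotes its parent.

For a probability measure $\mu$, define
$$S_{Q,H}(\mu)=\sum_{u\in Q}\ \sum_{v\in P\setminus Q}\mu(u)\mu(v)\rho_H(u,v),\qquad \theta_{Q,H}(\mu)=\frac{S_{Q,H}(\mu)}{\mu(Q)\mu(P)}.$$
Set $\theta_{Q,H}(\mu)=0$ if $\mu(Q)=0$. Otherwise
$$0\le\theta_{Q,H}(\mu)\le1-\mu(Q)/\mu(P).\tag{2}$$

Let $f^\pm_{Q,H}=(2\pm\chi_H)\mathbf 1_Q$, so that $\mu(Q)\le\mu(f^\pm_{Q,H})\le3\mu(Q)$. Define $\Phi_T(\mu)$ as the $\ell_1$-direct sum of the coordinates
$$\sigma_H\,\mu(H)\in\mathbb R\qquad\text{and}\qquad\sigma_H\,\theta_{Q,H}(\mu)\,\mathbf 1_{[0,\ \mu(f^\pm_{Q,H})]}\in L_1[0,3],$$
over all $H$, all non-root cells $Q$, and both signs.

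For a signed measure $h$, write
$$\varepsilon_{Q,H}(h)=|h(Q)|+|h(\chi_H\mathbf 1_Q)|.$$

### 2.2. The lower estimate

**Lemma 5.** *For every hierarchy $T$, we have $W(\mu,\nu)\le4\|\Phi_T\mu-\Phi_T\nu\|_1$.*

*Proof.* Put $\eta=\mu-\nu$ and $\theta_{Q,H}=\theta_{Q,H}(\mu)$.

**What the coordinates control.** For $\theta,\theta',a,a'\ge0$,
$$\|\theta\mathbf 1_{[0,a]}-\theta'\mathbf 1_{[0,a']}\|_1\ge\theta\min\{a,|a-a'|\}.$$
If $a'\le a$, this follows by integrating over $[a',a]$. If $a'>a$, it follows because the norm equals $a|\theta-\theta'|+(a'-a)\theta'$.

Let $\sigma_H\Delta_{Q,H}$ be the contribution of the two coordinates $(Q,H,\pm)$ to $\|\Phi_T\mu-\Phi_T\nu\|_1$. Since $\max_\pm|\eta(f^\pm_{Q,H})|\ge\varepsilon_{Q,H}(\eta)$, we get
$$\Delta_{Q,H}\ge\theta_{Q,H}\min\{\mu(Q),\varepsilon_{Q,H}(\eta)\}.$$

Call $Q$ *crowded* if $\nu(Q)>2\mu(Q)$. If $Q$ is crowded, then $\varepsilon_{Q,H}(\eta)\ge\mu(Q)$. If not, then $\varepsilon_{Q,H}(\eta)\le4\mu(Q)$. Hence
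$$\begin{aligned}\theta_{Q,H}\,\mu(Q)&\le\Delta_{Q,H}&&\text{if $Q$ is crowded},\\ \theta_{Q,H}\,\varepsilon_{Q,H}(\eta)&\le4\Delta_{Q,H}&&\text{otherwise}.\end{aligned}\tag{3}$$

**Random representatives.** For each cell with $\mu(Q)>0$, choose $p_Q\in Q$ as follows. Sample $p_X$ from $\mu$. If $p_P\in Q$, set $p_Q=p_P$. Otherwise sample $p_Q$ independently from $\mu(\cdot\mid Q)$. By induction, $p_Q$ has law $\mu(\cdot\mid Q)$. Therefore
$$\mathbb E\rho_H(p_Q,p_P)=\theta_{Q,H},\qquad\mathbb E\Big[\mathbf 1_{\{p_P\notin Q\}}\sum_{u\in Q}\mu(u)\rho_H(u,p_P)\Big]=\mu(Q)\theta_{Q,H}.\tag{4}$$

**A minorant of the test function.** Let $g$ be 1-Lipschitz. The cone $g_p=g(p)-\rho(p,\cdot)$ satisfies
$$g-2\rho(p,\cdot)\le g_p\le g.$$

Call a non-root cell $Q$ *blocked* if either $\mu(Q)=0$, or $Q$ is crowded and $p_P\notin Q$. Call a cell *reached* if neither it nor any of its ancestors is blocked. Define $\tilde g(z)=g_{p_Q}(z)$, where $Q$ is the smallest reached cell containing $z$. Then $\tilde g\le g$, and
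$$\tilde g=g_{p_X}+\sum_{Q\ne X\text{ reached}}\mathbf 1_Q\,(g_{p_Q}-g_{p_P}).$$
A reached crowded cell has $p_Q=p_P$, so it contributes zero. Since $\nu(g-\tilde g)\ge0$,
$$\eta(g)\le\eta(g_{p_X})+\sum_{\substack{Q\ne X,\ \mu(Q)>0\\Q\text{ not crowded}}}\big|\eta\big(\mathbf 1_Q(g_{p_Q}-g_{p_P})\big)\big|+\mu(g-\tilde g).\tag{5}$$

We bound the three terms in turn. As $\eta(X)=0$, the first is at most $\sum_H\sigma_H|\eta(H)|$.

For the second, use the identity
$$g_u-g_v=g(u)-g(v)+\sum_H\sigma_H\rho_H(u,v)\chi_H(u)\chi_H.$$
Together with $|g(u)-g(v)|\le\rho(u,v)$, it gives
$$|\eta(\mathbf 1_Q(g_u-g_v))|\le\sum_H\sigma_H\rho_H(u,v)\,\varepsilon_{Q,H}(\eta).$$
By (3) and (4), the second term has expectation at most $4\sum_{Q\text{ not crowded}}\sum_H\sigma_H\Delta_{Q,H}$.

For the third, let $\mu(u)>0$. If $\{u\}$ is reached, then $\tilde g(u)=g(u)$. Otherwise consider the largest blocked cell $Q$ containing $u$. It has positive $\mu$-mass, so it is crowded and $p_P\notin Q$. Also $g(u)-\tilde g(u)\le2\rho(u,p_P)$. By (3) and (4), the third term has expectation at most $2\sum_{Q\text{ crowded}}\sum_H\sigma_H\Delta_{Q,H}$.

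Take expectations in (5), and then maximize over $g$. ∎

### 2.3. The derivative of $\Phi_T$

Fix a probability measure $\lambda$, and ignore cells of $\lambda$-mass zero. Put
$$M_{Q,H}=S_{Q,H}(\lambda)/\lambda(P)=\lambda(Q)\theta_{Q,H}(\lambda).$$
Regard $S$, $M$ and $\theta$ as rational functions of the positive variables $\lambda(z)$, $z\in\operatorname{supp}\lambda$. For any signed measure $h$ on $\operatorname{supp}\lambda$, let $\partial_h$ denote the directional derivative. Define
$$N^\lambda_P(h)=\sum_{Q\text{ child of }P}\ \sum_H\sigma_H\Big(|\partial_hM_{Q,H}|+\theta_{Q,H}(\lambda)\,\varepsilon_{Q,H}(h)\Big).$$
This is a seminorm in $h$, and it depends only on $h|_P$.

**Lemma 6.** *Let $\pi$ be a coupling of $\mu$ and $\nu$, and put $\lambda_\tau=(1-\tau)\mu+\tau\nu$. Then*
$$\|\Phi_T\mu-\Phi_T\nu\|_1\le\sum_{\pi(x,y)>0}\pi(x,y)\Big(\rho(x,y)+10\int_0^1\sum_PN_P^{\lambda_\tau}(\delta_x-\delta_y)\,d\tau\Big).$$

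*Proof.* We have $\mu-\nu=\sum\pi(x,y)(\delta_x-\delta_y)$. So the scalar coordinates contribute at most $\sum\pi(x,y)\rho(x,y)$.

Along $\lambda_\tau$, every other coordinate is $\sigma_H$ times a path $\theta\mathbf 1_{[0,a]}$, where $\theta$ and $a$ are smooth on $(0,1)$. The path is continuous on $[0,1]$, since $\theta\le1$ and $a\le3\lambda_\tau(Q)$. Its length is at most $\int_0^1(a|\dot\theta|+\theta|\dot a|)\,d\tau$.

With $h=\nu-\mu$, we have $\lambda_\tau(Q)\dot\theta=\partial_hM_{Q,H}-\theta h(Q)$. Thus
$$a|\dot\theta|+\theta|\dot a|\le3|\partial_hM_{Q,H}|+5\theta\,\varepsilon_{Q,H}(h).$$
Sum over the coordinates and apply the triangle inequality for $N_P^{\lambda_\tau}$. ∎

For a set $A$ containing a point $x\in\operatorname{supp}\lambda$, define the mean distance
$$r(x,A)=\frac1{\lambda(A)}\sum_{v\in A}\lambda(v)\rho(x,v).$$

**Lemma 7.** *Let $x\in P\cap\operatorname{supp}\lambda$, and let $Q_x$ be the child of $P$ containing $x$. Then*
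$$N_P^\lambda(\delta_x)\le6r(x,P)+2r(x,Q_x).\tag{6}$$
*If also $y\in Q_x\cap\operatorname{supp}\lambda$, then*
$$N^\lambda_P(\delta_x-\delta_y)\le4\rho(x,y)\log\frac{\lambda(P)}{\lambda(Q_x)}.\tag{7}$$

*Proof.* Direct differentiation gives
$$\partial_{\delta_x}S_{Q,H}=\begin{cases}\sum_{v\in P\setminus Q_x}\lambda(v)\rho_H(x,v),&Q=Q_x,\\ \sum_{v\in Q}\lambda(v)\rho_H(x,v),&Q\ne Q_x.\end{cases}\tag{8}$$
Hence $\sum_{Q,H}\sigma_H\partial_{\delta_x}S_{Q,H}\le2\lambda(P)r(x,P)$. The triangle inequality through $x$ gives
$$\sum_{Q,H}\sigma_HS_{Q,H}\le2\lambda(P)^2r(x,P),\qquad\sum_H\sigma_H\theta_{Q_x,H}\le r(x,Q_x)+r(x,P).$$
By the quotient rule, $\sum_{Q,H}\sigma_H|\partial_{\delta_x}M_{Q,H}|\le4r(x,P)$. Finally, $\varepsilon_{Q,H}(\delta_x)$ equals $2$ for $Q=Q_x$ and $0$ otherwise. This proves (6).

For (7), put $h=\delta_x-\delta_y$. Then $h(P)=0$, so (8) gives
$$\sum_Q|\partial_hM_{Q,H}|\le2\rho_H(x,y)\big(1-\lambda(Q_x)/\lambda(P)\big).$$
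Also $\varepsilon_{Q,H}(h)$ equals $2\rho_H(x,y)$ for $Q=Q_x$ and $0$ otherwise. Now use (2) and $1-t\le\log(1/t)$. ∎

### 2.4. A random hierarchy

Give each cut $H$ an independent exponential time $\xi_H$ of rate $\sigma_H$. Let $H_x$ be whichever of $H$ and $X\setminus H$ contains $x$, and put
$$A_t(x)=\bigcap_{H:\ \xi_H\le t}H_x.$$
For each $t$, these sets partition $X$. The partitions refine as $t$ grows. Almost surely the partition is trivial for small $t$ and consists of singletons for large $t$.

Let $\kappa$ be uniform on $[0,1)$ and independent of the $\xi_H$. Put $t_k=e^{k+\kappa}$ for $k\in\mathbb Z$. The distinct sets $A_{t_k}(x)$ form our random hierarchy $T$.

**Lemma 8.** *For $x\in\operatorname{supp}\lambda$ and $y\in X$,*
$$\mathbb E\sum_{k\in\mathbb Z}\mathbf 1_{\{y\notin A_{t_{k+1}}(x)\}}\,r(x,A_{t_k}(x))\le e\,\rho(x,y)\log\frac1{\lambda(x)}.$$

*Proof.* Write $A_t=A_t(x)$. We first show that, for every fixed set $G\ni x$,
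$$\int_0^\infty\mathbb E\,r(x,G\cap A_t)\,dt\le\log\frac1{\lambda(x)}.\tag{9}$$
The process $G\cap A_t$ is a finite-state Markov chain, in which each $H$ sends the state $A$ to $A\cap H_x$ at rate $\sigma_H$. Its generator, applied to the function $\log\lambda(A)$, is
$$\sum_H\sigma_H\log\Big(1-\frac{\lambda(A\setminus H_x)}{\lambda(A)}\Big)\le-\sum_H\sigma_H\frac{\lambda(A\setminus H_x)}{\lambda(A)}=-r(x,A).$$
Thus $\frac{d}{dt}\mathbb E\log\lambda(G\cap A_t)\le-\mathbb E\,r(x,G\cap A_t)$. Since $\lambda(x)\le\lambda(G\cap A_t)\le1$, integration proves (9).

Now average over $\kappa$ and take a union bound over the cuts separating $x$ from $y$. The expectation in the lemma is at most
$$\sum_H\rho_H(x,y)\int_0^\infty\mathbb E\big[\mathbf 1_{\{\xi_H\le et\}}r(x,A_t)\big]\frac{dt}t.\tag{10}$$

We split the event $\{\xi_H\le et\}$ in two. On $\{\xi_H\le t\}$ we have $A_t=H_x\cap A_t$, and the random set $H_x\cap A_t$ is independent of $\xi_H$. The event $\{t<\xi_H\le et\}$ has probability at most $(e-1)\sigma_Ht$, conditionally on the history up to time $t$. Therefore
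$$\mathbb E\big[\mathbf 1_{\{\xi_H\le et\}}r(x,A_t)\big]\le\sigma_Ht\,\Big(\mathbb E\,r(x,H_x\cap A_t)+(e-1)\,\mathbb E\,r(x,A_t)\Big).$$
Insert this in (10), and apply (9) with $G=H_x$ and with $G=X$. ∎

### 2.5. Completion of the proof

Fix $x,y\in\operatorname{supp}\lambda$. Consider first the cells $P$ for which $x$ and $y$ lie in the same child. Their bounds (7) telescope to at most $4\rho(x,y)\log(1/\lambda(x))$.

For every other non-leaf cell, use $N_P^\lambda(\delta_x-\delta_y)\le N^\lambda_P(\delta_x)+N^\lambda_P(\delta_y)$. If such a cell contains $x$, there is a unique $k$ with $P=A_{t_k}(x)$ and $Q_x=A_{t_{k+1}}(x)$, and then $y\notin Q_x$. By (6) and a shift of index, the terms $N^\lambda_P(\delta_x)$ total at most $8$ times the sum in Lemma 8. The same holds with $x$ and $y$ exchanged. Since $4+8e<26$,
$$\mathbb E\sum_PN_P^\lambda(\delta_x-\delta_y)\le26\,\rho(x,y)\log\frac1{\lambda(x)\lambda(y)}.\tag{11}$$

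There are finitely many hierarchies. Define
$$\Phi=4\bigoplus_T\Pr(T)\,\Phi_T.$$
Lemma 5 gives the lower bound in Theorem 2.

For the upper bound, note that $\lambda_\tau(x)\lambda_\tau(y)\ge\tau(1-\tau)\mu(x)\nu(y)$ and $\int_0^1\log\frac1{\tau(1-\tau)}\,d\tau=2$. Lemma 6 and (11) now give
$$\|\Phi\mu-\Phi\nu\|_1\le4\sum_{\pi(x,y)>0}\pi(x,y)\rho(x,y)\Big(521+260\log\frac1{\mu(x)\nu(y)}\Big),$$
which implies the stated bound.

For the last assertion, first embed $X$ into $L_1$. Then take $\pi$ optimal, and use that all atoms have mass at least $1/s$. ∎

## 3. Proof of Theorem 3

Put $\Gamma=c_1(\mathrm{TC}(Y))$. For $v\in\mathrm{TC}(Y)$ we have
$$\tfrac12\sum_x|v(x)|\le\|v\|\le\tfrac n2\sum_x|v(x)|,$$
so $\Gamma\le n$. We may therefore assume that $n$ exceeds a large universal constant.

Adding copies of a fixed point to a multiset embeds $\mathcal P_{s'}$ into $\mathcal P_s$ for $s'\le s<\infty$, up to a rescaling of distances. Also $\mathcal P_{s'}\subseteq\mathcal P_\infty$. So we may take $s=n^{10}$.

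By repetition, there are protocols with error at most $0.01$ that use $b'\lesssim b$ bits. Put $K=100b'$. We will show that $\Gamma\lesssim KD$. This is clear if $K>n$, so assume $K\le n$.

### Step 1. A dual certificate

We claim that there are finite families $(u_j)$ and $(v_l)$ in $\mathrm{TC}(Y)$, with at most $n^2$ vectors $u_j$, such that
$$\sum_j\|u_j\|\le1,\qquad\gamma:=\sum_l\|v_l\|\ge\frac\Gamma2,\qquad\sum_l|v_l(f)|\le\sum_j|u_j(f)|\quad\text{for all }f:Y\to\mathbb R.\tag{12}$$

Let $\mathcal N$ be a finite $(1/\Gamma)$-net in the unit sphere of $\mathrm{TC}(Y)$. Consider the linear program that minimizes $A$ over weights $a_S\ge0$, $S\subseteq Y$, subject to
$$\sum_Sa_S\rho_S(x,y)\le A\rho(x,y)\quad(x,y\in Y),\qquad\sum_Sa_S|v(S)|\ge1\quad(v\in\mathcal N).$$
It is feasible. For any feasible point, $\sum_Sa_S|v(S)|\le A\|v\|$ for all $v$. If $A<\Gamma/2$, the net property also gives $\sum_Sa_S|v(S)|\ge\|v\|/2$ for all $v$. This would be an embedding into $\ell_1$ of distortion less than $\Gamma$. So the optimum is at least $\Gamma/2$.

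By duality, there are $w_{xy},z_v\ge0$ with $\sum w_{xy}\rho(x,y)\le1$ and $\sum z_v\ge\Gamma/2$, such that
$$\sum_{v\in\mathcal N}z_v|v(S)|\le\sum_{x,y}w_{xy}\rho_S(x,y)\qquad(S\subseteq Y).$$
Take the $u_j$ to be the vectors $w_{xy}(\delta_x-\delta_y)$, and the $v_l$ to be the vectors $z_vv$. Integrating over the level sets $S=\{f>t\}$ proves (12).

### Step 2. Two random vectors

Let $E$ be the $\ell_1$-sum of $n$ copies of $\mathrm{TC}(Y)$. Take independent standard Cauchy variables $\zeta_{ij}$ and $\zeta'_{il}$, and define $U,V\in E$ by
$$U=n^2\Big(\sum_j\zeta_{ij}u_j\Big)_{i=1}^n,\qquad V=n^2\Big(\sum_l\zeta'_{il}v_l\Big)_{i=1}^n.$$

A linear functional $\varphi$ on $E$ is given by functions $f_1,\dots,f_n$ on $Y$. By (12),
$$\mathbb E\cos\varphi(V)=e^{-n^2\sum_{i,l}|v_l(f_i)|}\ \ge\ e^{-n^2\sum_{i,j}|u_j(f_i)|}=\mathbb E\cos\varphi(U).\tag{13}$$
So $V$ is smaller than $U$ when tested by any functional. We now show that its norm is nevertheless larger by a factor of order $\Gamma$.

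Put $R=n^3\log n$, and let $U_1,\dots,U_K$ be independent copies of $U$, independent of $V$. We claim that
$$\Pr\Big[\sum_k\|U_k\|>400KR\Big]\le0.01+\frac1n,\qquad\Pr\Big[\|V\|<\frac{\Gamma R}{32}\Big]\le\frac{32}{\log n}.\tag{14}$$

For the first bound, $\sum_k\|U_k\|$ is at most a weighted sum of at most $n^4$ absolute values of Cauchy variables, with total weight at most $Kn^3$. With probability at least $1-1/n$, none of these absolute values exceeds $n^5$. Moreover,
$$\mathbb E\big[|\zeta|\mathbf 1_{\{|\zeta|\le n^5\}}\big]=\tfrac1\pi\log(1+n^{10})\le4\log n.$$
Markov's inequality gives the first bound.

For the second, let $Z=\gamma^{-1}\|\sum_l\zeta'_{1l}v_l\|$ and $a_l=\|v_l\|/\gamma$. For $t\ge1$,
$$\Pr[a_l|\zeta'_{1l}|>t]=\tfrac2\pi\arctan(a_l/t)\ge a_l/(2t).$$
Hence $\max_la_l|\zeta'_{1l}|>t$ with probability at least $1-e^{-1/(2t)}\ge1/(4t)$.

Condition on all absolute values, and on all signs except that of the largest term. Since $\max_\pm\|w\pm v\|\ge\|v\|$, we obtain $\Pr[Z>t]\ge1/(8t)$. Therefore $\min\{Z,n\}$ has mean $q\ge\frac18\log n$ and variance at most $nq$.

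By Chebyshev's inequality, a sum of $n$ independent copies of $\min\{Z,n\}$ is at least $nq/2$, except with probability $4/q$. Since $\|V\|/(n^2\gamma)$ is a sum of $n$ independent copies of $Z$, this proves (14).

### Step 3. Encoding vectors by multisets

Fix $o\in Y$. Identify $E$ with $\mathbb R^{n(n-1)}$ by using, in each copy of $Y$, the masses at the points other than $o$ as coordinates. Put $L=n^8$ and $\mathbb T=(\mathbb R/L\mathbb Z)^{n(n-1)}$.

Define $J:\mathbb T\to\mathcal P_s(X)$ as follows. Represent $y\in\mathbb T$ with coordinates in $[0,L)$, and round them down. Use these integers as multiplicities of the corresponding points of $X$. In each copy of $Y$, add points at $o$ until that copy holds $nL$ points. The total is $n^2L=s$.

The natural map $E\to\mathrm{TC}(X)$ is isometric. Indeed, on each copy choose an optimal 1-Lipschitz test function with values in $[0,\operatorname{diam}Y]$. Their union is 1-Lipschitz, by the separation hypothesis.

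Each coordinate vector of $E$ has norm at most $n$. So, if adding $w\in E$ to $y$ causes no coordinate to wrap around, then
$$\big|\,sW(J(y+w),J(y))-\|w\|\,\big|\le n^3\le R.\tag{15}$$

Indicators of points of $Y$ are 1-Lipschitz. By (12), each coordinate of $U$ or $V$ is therefore Cauchy with scale at most $n^2$. Let $w$ be a signed sum of at most $K$ of the vectors $U_1,\dots,U_K,V$, and let $y$ be uniform on $\mathbb T$ and independent of $w$. Using $\min\{1,t\}\le\sqrt t$ and $\mathbb E|\zeta|^{1/2}=\sqrt2$, we get
$$\Pr[\text{some coordinate wraps around}]\le n^2\sqrt{2Kn^2/L}\le\sqrt{2/n}.\tag{16}$$

### Step 4. Two experiments that the protocol must distinguish

Suppose, for a contradiction, that $\Gamma>64\cdot401\,KD$. Put $r=401KR$, and take the $b'$-bit protocol for the threshold $r/s$.

Let $y$ be uniform on $\mathbb T$, and let $\alpha_k,\beta_k$ $(1\le k\le K)$ be uniform bits. All of these are independent of each other and of the earlier variables. For $z,z'\in\mathbb T$, the *experiment $(z,z')$* runs the protocol on the inputs
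$$J\Big(z+\sum_{k=2}^K\alpha_kU_k\Big),\qquad J\Big(z'+\sum_{k=2}^K\beta_kU_k\Big).$$

Apply (14)–(16), writing $o(1)$ for terms that tend to zero as $n\to\infty$.

- In experiment $(y,y)$, the inputs satisfy $sW\le r$ with probability at least $0.99-o(1)$.
- In experiment $(y+V,y)$, they satisfy $sW\ge\Gamma R/32-r>Dr$ with probability at least $0.99-o(1)$.

For large $n$, the probabilities of the answer "near" in the two experiments therefore differ by more than $0.9$.

### Step 5. The protocol cannot distinguish them

Let $\omega$ consist of the public coins and $U_2,\dots,U_K$. Given $\omega$, let $\psi_\omega(z,z')$ be the entrywise square root of the law of the transcript in experiment $(z,z')$. It is a Euclidean unit vector.

The $\alpha_k$ and $\beta_k$ act as independent private coins. By the rectangle property of protocols, each entry of $\psi_\omega$ factors as
$$\psi_\omega(z,z')_\tau=A_\tau(z)B_\tau(z'),\qquad A_\tau,B_\tau\ge0.$$
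The inequality $B_\tau(z)^2+B_\tau(z')^2\ge2B_\tau(z)B_\tau(z')$ gives
$$\langle\psi_\omega(z,z),\psi_\omega(z',z)\rangle+\langle\psi_\omega(z,z'),\psi_\omega(z',z')\rangle\ge2\langle\psi_\omega(z,z),\psi_\omega(z',z')\rangle.$$
All these are unit vectors, so we obtain the inequality of [BJKS]:
$$\|\psi_\omega(z,z)-\psi_\omega(z',z)\|^2\le2\|\psi_\omega(z,z)-\psi_\omega(z',z')\|^2.\tag{17}$$

Let $\Pi$ be the transcript of experiment $(y+\alpha_1U_1,\ y+\beta_1U_1)$, and put $\Xi=(\omega,y,U_1)$. The pairs $(\alpha_k,\beta_k)$ are independent given $\Xi$, so their mutual informations with $\Pi$ satisfy
$$\sum_{k=1}^KI(\Pi;\alpha_k,\beta_k\mid\Xi)\le H(\Pi)\le b'.$$
The summands are equal by symmetry. Hence the first is at most $1/100$.

Given $\Xi$, this first summand is the average relative entropy of four transcript laws with respect to their mean. Apply $\mathrm{KL}(p\|q)\ge\|\sqrt p-\sqrt q\|^2$ to the two laws with $\alpha_1=\beta_1$, and then use the triangle inequality. With $F_\omega(z)=\psi_\omega(z,z)$, this gives
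$$\mathbb E\|F_\omega(y+U_1)-F_\omega(y)\|^2\le\frac8{100}.\tag{18}$$

For fixed $\omega$, expand $F_\omega$ in the characters $e^{i\varphi}$ of $\mathbb T$. By Parseval's identity and (13),
$$\begin{aligned}\mathbb E_{y,V}\|F_\omega(y+V)-F_\omega(y)\|^2&=2\sum_\varphi\big(1-\mathbb E\cos\varphi(V)\big)\|\widehat{F_\omega}(\varphi)\|^2\\&\le\mathbb E_{y,U_1}\|F_\omega(y+U_1)-F_\omega(y)\|^2.\end{aligned}$$
Combining this with (17) and (18), we get
$$\mathbb E\|\psi_\omega(y+V,y)-\psi_\omega(y,y)\|^2\le0.16.$$

The total variation distance between laws $p$ and $q$ is at most $\|\sqrt p-\sqrt q\|$. So the probabilities of the answer "near" in the two experiments differ by at most $0.4$. This contradicts Step 4. Hence $\Gamma\le64\cdot401\,KD\lesssim bD$. ∎

## 4. Proofs of Theorem 1 and Corollary 4

We use the standard passage from Hilbert embeddings to sketches.

**Lemma 9.** *Suppose that $0<\alpha\le1$, and that $F$ maps $(\mathcal M,\rho)$ into Hilbert space with $\rho(x,y)^\alpha\le\|Fx-Fy\|\le A\rho(x,y)^\alpha$. Then $\mathcal M$ is $(4,(100A)^{1/\alpha})$-estimable.*

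*Proof.* Given $r$, put $w=10Ar^\alpha$. Use public coins to choose a standard Gaussian functional $G$ and a uniform $u\in[0,1]$. Label $x$ by $\lfloor G(Fx)/w+u\rfloor$.

If $\rho(x,y)\le r$, the labels differ with probability at most $\mathbb E|G(Fx-Fy)|/w\le1/10$. If $\rho(x,y)>(100A)^{1/\alpha}r$, then $\|Fx-Fy\|>10w$, and the labels agree with probability at most $1/10$.

One player sends a public random 3-bit hash of her label. The other announces whether it matches his. The error is at most $1/10+1/8<1/3$. ∎

### Proof of Theorem 1

**Upper bounds.** Theorem 2 gives $c_1(\mathcal M)\lesssim\log s$. Averaging each measure with the uniform measure on $[m]^d$ halves all distances and makes every atom at least $1/(2m^d)$. So Theorem 2 also gives $c_1(\mathcal M)\lesssim d\log m$. Lemma 9 with $\alpha=1/2$ then gives the 4-bit protocol.

**Lower bounds.** We first pack copies of a small grid. Let $a,k\ge2$, $Y=[a]^k$ and $n=a^k$. Then $\operatorname{diam}Y=k(a-1)\le n$.

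An $\ell_1$-ball of radius $k$ in $\mathbb Z^k$ has at most $2^k\binom{2k}k\le8^k$ points. So we can greedily choose $n$ points $z\in[8a]^k$ at mutual distances greater than $k$. The translates $2az+Y$ lie in $[16a^2]^k\subseteq[a^6]^k$. Their mutual distances are at least $2ak-k(a-1)\ge\operatorname{diam}Y$.

If $\mathcal M$ is $(b,D)$-estimable, Theorem 3 and (1) therefore give
$$bD\gtrsim k\log a\qquad\text{whenever } a^6\le m,\quad k\le d,\quad a^{10k}\le s.\tag{19}$$

We may assume that $\Lambda$ exceeds a large constant, and in particular that $s\ge2^{20}$. We may also assume $m\ge64$. Indeed, if $m<64$ then $d$ is large, and unary coding embeds $[64]^{\lfloor d/64\rfloor}$ isometrically in $\{0,1\}^d$. This replacement changes $\Lambda$ by at most a constant factor.

Now choose
$$a=\big\lfloor\min\{m^{1/6},s^{1/20}\}\big\rfloor,\qquad k=\min\Big\{d,\Big\lfloor\frac{\log s}{10\log a}\Big\rfloor\Big\}.$$
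Then $a,k\ge2$, the conditions in (19) hold, and $k\log a\gtrsim\Lambda$. This proves (a). Lemma 9 with $\alpha=1/2$ then gives $c_{\rm neg}(\mathcal M)\gtrsim\Lambda$, which proves (b). ∎

### Proof of Corollary 4

**(1)** The space $\ell_p^d$ embeds isometrically in $L_1$, so Theorem 2 gives the upper bound. It contains $[s]^2$ with distortion at most $\sqrt2$, so Theorem 1 gives $c_{\rm neg}(\mathcal P_s(\ell_p^d))\gtrsim\log s$. Uniform measures on $s$ distinct points are dense in $\mathcal P_s(\ell_p^d)$, and embeddings extend by continuity.

**(2)** The lower bound follows from Lemma 9 and Theorem 1(a). The upper bound follows from Theorem 1(b), since $\|x-y\|_1^\alpha$ is Hilbertian for $\alpha\le1/2$.

**(3)** Let $G_k$ be either family of graphs, with unit edge lengths. These graphs are series-parallel, so $c_1(G_k)\lesssim1$ by [GNRS]. Also $\log|V(G_k)|\asymp k$. The upper bounds follow as for grids.

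For the lower bound, [GO, Theorem 1.2] gives $c_1(\mathrm{TC}(G_j))\gtrsim j$. The graph $G_{2j+2}$ is obtained from $G_j$ by replacing each edge with $G_2$, and then each resulting edge with $G_j$. In every copy of $G_2$, select an edge disjoint from its two terminals.

The selected edges become $|E(G_j)|\ge|V(G_j)|$ isometric copies of $G_j$. Their mutual distances are at least the distance between the terminals of $G_j$, which equals its diameter. For $k\ge2j+2$, the graph $G_k$ contains a rescaled isometric copy of $G_{2j+2}$. Apply Theorem 3 with $Y=G_j$ and $j=\lfloor c\min\{\log s,k\}\rfloor$, where $c$ is small enough. If $j=0$, the bound is trivial. Lemma 9 gives the bound on $c_{\rm neg}$. ∎
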